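\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sign}}
\newcommand{\lo}{\mathrm{lower}}
\newcommand{\up}{\mathrm{upper}}

\title{Integer programming in fixed dimension in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider an integer linear program with a fixed number of variables and $m$ constraints, in which every coefficient has at most $s$ bits. We give a deterministic algorithm that solves it with $O(m+s)$ arithmetic operations on $O(s)$-bit numbers. This bound was known for two variables. For three or more, the best previous bound was Eisenbrand's randomized $O(m+s\log m)$ from 2003. The algorithm also handles continuous variables. We then derive two further bounds. The number of operations can be reduced to $O(m+\sigma)$, where $\sigma$ is the bit length of the entries of the constraint matrix alone. The problem can also be solved with $O(m\,\mathsf M(s)+s\log^{O(1)}s)$ bit operations, where $\mathsf M(s)$ is the cost of $s$-bit multiplication.
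\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec_intro}

Integer programming with few variables is a basic problem of both computational geometry and algorithmic number theory. The input is a matrix $A\in\Z^{m\times d}$ and vectors $b\in\Z^m$ and $c\in\Z^d$, all with entries of at most $s$ bits. The task is to solve
\begin{equation}\label{eq_ip}
    \min\{c\cdot x \mid Ax\le b,\ x\in\Z^p\times\R^{d-p}\},
\end{equation}
that is, to find an optimal solution or to report that the program is infeasible or unbounded. The pure integer case is $p=d$. We regard $d$ as a constant and measure time by the number of arithmetic operations on $O(s)$-bit numbers.

Two special cases suggest what to aim for. Without integrality, Megiddo \cite{megiddo1984} solves \eqref{eq_ip} in $O(m)$ time. With two integer variables and one constraint, \eqref{eq_ip} already expresses the greatest common divisor, which Euclid's algorithm finds in $O(s)$ time. It is natural to ask whether the general problem costs no more than the sum of the two.

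For feasibility it does not. Lenstra \cite{lenstra1983} gives the first polynomial algorithm in fixed dimension, and his feasibility test can be implemented in $O(m+s)$ time. Optimizing by binary search then takes $O(ms+s^2)$ time (see \cite{eisenbrand2003}). Kannan \cite{kannan1987} and Reis and Rothvoss \cite{reis2023}, among others, improve the dependence on $d$, which we do not study here. Clarkson \cite{clarkson1995} reduces an integer program, in $O(m)$ expected time, to an expected $O(\log m)$ programs with $O(1)$ constraints each. Eisenbrand \cite{eisenbrand2003} solves each such program in $O(s)$ time, and so obtains an expected running time of $O(m+s\log m)$.

More is known in the plane. Eisenbrand and Rote \cite{eisenbrand2001a} give a deterministic $O(m+s\log m)$ time algorithm, and Eisenbrand and Laue \cite{eisenbrand2005} reach $O(m+s)$. As far as we can determine, it has remained open whether their bound holds in higher dimension, even for $d=3$ and even with randomization.

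\subsection*{Our results}
We show that the planar bound holds deterministically in every fixed dimension.

\begin{theorem}\label{thm_main}
For every fixed $d$ and every $0\le p\le d$, the program \eqref{eq_ip} can be solved deterministically with $O(m+s)$ arithmetic operations on $O(s)$-bit integers.
\end{theorem}

The term $m$ is needed to read the input, and the term $s$ matches Euclid's algorithm. We give two applications. The first shows that large entries in $b$ and $c$ cost no extra operations.

\begin{theorem}\label{thm_matrix}
If the entries of $A$ have at most $\sigma$ bits, then for fixed $d$ the program \eqref{eq_ip} can be solved deterministically with $O(m+\sigma)$ arithmetic operations on $O(s)$-bit integers.
\end{theorem}

The second concerns bit complexity. Let $\mathsf M(s)=s\log^{O(1)}s$ bound the cost of multiplying or dividing $O(s)$-bit integers. In the plane, $O((m+\log m\log s)\mathsf M(s))$ bit operations suffice \cite{eisenbrand2001a}. For $d\ge3$, the operation count of \cite{eisenbrand2003} translates into a bound that is at least quadratic in $s$. Ours is nearly linear.

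\begin{theorem}\label{thm_bit}
For fixed $d$, a program \eqref{eq_ip} with $m$ distinct constraints can be solved deterministically with $O(m\,\mathsf M(s)+s\log^{O(1)}s)$ bit operations.
\end{theorem}

Our method resembles an idea that Kweon and Zhu \cite{kweon2023} introduce for matching a convex polygon to a convex polyhedron. They extend Megiddo's prune-and-search to lines that come in indexed groups of parallel lines. The lines are never listed. The search stores only ranges of indices, and each round works with a few representatives of the groups, so its cost is governed by the number of groups. Our search over lattice widths has a similar form. In the statement below, $\pi\colon\R^d\to\R^p$ is the projection onto the first $p\ge1$ coordinates, and $w(K)$ is the lattice width of $\pi(K)$, defined in Section~\ref{sec_prelim}.

\begin{theorem}\label{thm_search}
Consider $m$ groups of parallel halfspaces
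\[
    H_i^j=\{x\in\R^d\mid a_i\cdot x\le b_i+2^jg_i\},\qquad 1\le i\le m,\quad 0\le j\le J,
\]
where $a_i\in\Z^d$ and $b_i,g_i\in\Z_{\ge0}$ have $O(s)$ bits and $J=O(s)$. Let $K_j=\bigcap_{i}H_i^j$. Suppose that $K_0$ is bounded, that $\pi(K_0)$ has nonempty interior, and that $w(K_0)\le\omega<w(K_J)$ for a given $O(s)$-bit integer $\omega$. Then the least $j$ with $w(K_j)>\omega$ can be found deterministically in $O(m+s)$ time.
\end{theorem}

The theorem of Kweon and Zhu cannot be applied here as it stands, because it needs an oracle that locates the target relative to any given hyperplane. We instead discard indices by computing lattice widths, and discard groups by Clarkson's sampling \cite{clarkson1995}, in the deterministic form of Chan \cite{chan2018}.

Several other ingredients also come from earlier work. Truncating a polytope until its width is about the flatness constant is due to Eisenbrand and Rote \cite{eisenbrand2001a}. Eisenbrand \cite{eisenbrand2003} finds such a truncation of a simplex in any fixed dimension, by reusing a reduced basis as the parameter changes. Eisenbrand and Laue \cite{eisenbrand2005} combine truncation with prune-and-search in the plane. Chan and Hair \cite{chan2025} remove a logarithm from a polygon overlap problem by making oracle calls cheaper as the search narrows.

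Two points are new. First, we apply sampling to the lattice width and not to the integer program, so no integer program is solved inside the sampling recursion. Second, each sample inherits $O(1)$ groups that fix its shape up to a factor depending only on the remaining index range. Lattice reduction for the sample then costs time proportional to the length of that range, which shrinks much faster than the number of samples grows.

\subsection*{Organization of the Paper}
Section~\ref{sec_prelim} fixes the model and collects the tools we need. Section~\ref{sec_search} proves Theorem~\ref{thm_search}, and Section~\ref{sec_main} deduces Theorem~\ref{thm_main} from it. Theorems~\ref{thm_matrix} and~\ref{thm_bit} are proved in Sections~\ref{sec_matrix} and~\ref{sec_bit}.

\section{Preliminaries}\label{sec_prelim}

We use the arithmetic model of \cite{eisenbrand2003,eisenbrand2005}. Addition, subtraction, multiplication, division with remainder and comparison of $O(s)$-bit integers take unit time, as does the handling of indices. A rational number is \textit{short} if it is stored as a quotient of two $O(s)$-bit integers. We never need to put fractions in lowest terms. Implied constants may depend on $d$, and $\|\cdot\|$ is the Euclidean norm.

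For a nonempty set $K\subset\R^d$ and a vector $u\in\R^p$, let
\[
    w_u(K)=\sup_{x,y\in K}u\cdot\pi(x-y)\qquad\text{and}\qquad w(K)=\inf_{u\in\Z^p\setminus\{0\}}w_u(K).
\]
We call $w(K)$ the \textit{lattice width} of $K$. It is monotone under inclusion and invariant under translation, and $w(2K)=2w(K)$. For a polytope $K$, we write $\vol(K)$ for the $p$-dimensional volume of $\pi(K)$, and we call $K$ \textit{solid} if $\vol(K)>0$. Lattice width matters because of Khinchine's flatness theorem.

\begin{lemma}[see \cite{kannan1988}]\label{lemma_flat}
There is an integer $\omega_p\ge1$, depending only on $p$, such that every solid polytope $K$ with $w(K)>\omega_p$ contains a point of $\Z^p\times\R^{d-p}$.
\end{lemma}

A \textit{basis} always means a lattice basis. For a basis $U=(u_1,\dots,u_p)$ of $\Z^p$ and a solid polytope $K$, let
\[
    w_U(K)=\prod_{k=1}^pw_{u_k}(K)\qquad\text{and}\qquad\delta(U,K)=\frac{w_U(K)}{\vol(K)}.
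\]
We call $\delta(U,K)$ the \textit{defect}. It is at least $1$, since $\pi(K)$ lies in a parallelepiped of volume $w_U(K)$.

We need three algorithmic tools. The first is linear programming.

\begin{lemma}[\cite{megiddo1984,chazelle1996,chan2018}]\label{lemma_lp}
For a linear program with $d$ variables and $n$ inequalities, all with short coefficients, feasibility and boundedness can be decided deterministically in $O(n)$ time. If the inequalities define a nonempty polytope, then in the same time we obtain an optimal vertex and a \emph{certificate}: at most $d$ of the inequalities over which the objective has the same optimal value.
\end{lemma}

The second is the LLL algorithm \cite{lll1982}, which is fast when its starting basis is already nearly orthogonal. This follows from the usual potential argument (compare \cite{eisenbrand2003}). Put $\gamma=2^{p^2}$.

\begin{lemma}\label{lemma_lll}
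Let $p$ be any constant, let $Z$ be a nonsingular $p\times p$ matrix, and let $(u_1,\dots,u_p)$ be a basis of $\Z^p$, all with short entries. Write $\prod_k\|Zu_k\|=\delta\,|\det Z|$. In $O(1+\log\delta)$ time, we can find a basis $(u'_1,\dots,u'_p)$ of $\Z^p$ with $\prod_k\|Zu'_k\|\le\gamma\,|\det Z|$. Its bit length is at most a constant times that of $Z$, whatever the starting basis.
\end{lemma}
\begin{proof}
Scale $Z$ to be integral, and let $\lambda_1\le\dots\le\lambda_p$ be the successive minima of the lattice $Z\Z^p$. Sort the vectors $y_k=Zu_k$ by increasing length, so that $\|y_k\|\ge\lambda_k$ for all $k$. Hadamard's inequality gives $|\det Z|\le\lambda_1\cdots\lambda_p$. Hence, for every $r$,
\[
    \|y_1\|\cdots\|y_r\|\le\delta\,\lambda_1\cdots\lambda_r.
\]
Run the LLL algorithm on $y_1,\dots,y_p$, and let $\Lambda_r$ be the lattice generated by the first $r$ current vectors. Initially $\det\Lambda_r\le\delta\lambda_1\cdots\lambda_r$. At all times $\det\Lambda_r=\Omega(\lambda_1\cdots\lambda_r)$, by Minkowski's second theorem applied to $\Lambda_r$. Each swap multiplies $\prod_r\det\Lambda_r$ by less than $\sqrt{3/4}$, and the other steps leave this product unchanged. So there are $O(1+\log\delta)$ swaps, with $O(1)$ operations between consecutive ones. By \cite[Propositions 1.6 and 1.26]{lll1982}, all numbers remain short and the output satisfies the stated inequality.

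The vectors $Zu'_k$ are nonzero and integral, so each has length at least $1$ and therefore at most $\gamma|\det Z|$. Cramer's rule now bounds the entries of $u'_k$ in terms of $Z$ alone.
\end{proof}

The third is Chan's blockwise construction of an $\varepsilon$-net. We recall its proof.

\begin{lemma}[\cite{chan2018}]\label{lemma_net}
Fix $\varepsilon>0$. Given $n$ linear inequalities in $d+1$ variables with short coefficients, we can select $\varepsilon n+O(1)$ or fewer of them in $O(n)$ time so that every point satisfying the selected inequalities violates at most $\varepsilon n$ of the given ones.
\end{lemma}
\begin{proof}
Split the inequalities into blocks of a constant size $\beta$, and select the fewer than $\beta$ that are left over. Within a block, only $O(\beta^{d+1})$ subsets occur as the set of inequalities violated by a point, and we can list them in constant time. The greedy algorithm selects $O(\varepsilon^{-1}\log\beta)$ inequalities that meet every listed subset of size more than $\varepsilon\beta$. For large enough $\beta$, this is at most $\varepsilon\beta$ per block. A point satisfying all selected inequalities violates at most $\varepsilon\beta$ in each block.
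\end{proof}

\section{Prune-and-search for lattice width}\label{sec_search}

This section proves Theorem~\ref{thm_search}. Bisection on the index $j$ would examine all $m$ groups $\Theta(\log s)$ times. Sampling the groups would instead repeat a lattice reduction of cost $O(s)$ for each sample. We interleave the two so that neither cost is repeated in full.

\subsection{Probe}
Our oracle is a subroutine \textbf{Probe} that computes the lattice width of one polytope. Like Lenstra's algorithm \cite{lenstra1983}, it approximates the polytope and then reduces a basis. The approximation is the greedy one of Betke and Henk \cite{betke1993}. We also extract two sets of constant size: points $W$ that certify the width from inside, and inequalities $F$ that control the shape from outside.

\begin{proposition}\label{prop_probe}
There is a constant $\kappa$ with the following property. Let $K\subset\R^d$ be a nonempty polytope given by $n$ inequalities, and let $U$ be a basis of $\Z^p$, all with short entries. If $K$ is not solid, then \textbf{Probe}$(K,U)$ returns a short vector $u\in\Z^p\setminus\{0\}$ with $w_u(K)=0$ in $O(n)$ time. If $K$ is solid, then in $O(n+\log\delta(U,K))$ time it returns:
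\begin{enumerate}
    \item the number $w(K)$ and a vector $u\in\Z^p\setminus\{0\}$ with $w_u(K)=w(K)$;
    \item a set $W$ of at most $\kappa$ vertices of $K$ with $w(W)=w(K)$;
    \item a basis $U'$ of $\Z^p$ with $\delta(U',K)\le\kappa$;
    \item a set $F$ of at most $2d^2$ of the inequalities that defines a bounded set $K'\supset K$ with $w_{U'}(K')=w_{U'}(K)$.
\end{enumerate}
The output is short, with a bound on its length that does not depend on $U$.
\end{proposition}
\begin{proof}
For $k=1,\dots,p$, choose a nonzero integer vector $h_k$ orthogonal to the previously constructed vectors $z_1,\dots,z_{k-1}\in\R^p$. Find vertices $x_k^+$ and $x_k^-$ of $K$ that maximize and minimize $h_k\cdot\pi(x)$, and put $z_k=\pi(x_k^+-x_k^-)$. Then $h_k\cdot z_k=w_{h_k}(K)$. If this is zero, then $K$ is not solid and we return $h_k$. Otherwise we obtain linearly independent vectors $z_1,\dots,z_p$, and $K$ is solid. Let $Z$ be the matrix with these rows, and let $W_0$ be the set of the points $x_k^\pm$. All these objects are short, and they are found in $O(n)$ time.

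Write a vector $y\in\pi(K)-\pi(K)$ as $y=\sum_k\alpha_kz_k$. We have
\[
    h_k\cdot y=\alpha_k\,h_k\cdot z_k+\sum_{l>k}\alpha_l\,h_k\cdot z_l,
\]
and both $|h_k\cdot y|$ and $|h_k\cdot z_l|$ are at most $h_k\cdot z_k$. Thus $|\alpha_k|\le1+\sum_{l>k}|\alpha_l|$, which gives $\sum_k|\alpha_k|<2^p$. It follows that
\begin{equation}\label{eq_norm}
    \|Zu\|/p\le w_u(W_0)\le w_u(K)\le2^p\|Zu\|\qquad\text{for all }u\in\R^p,
\end{equation}
and that $\vol(K)=O(|\det Z|)$. Conversely, $\pi(K)$ contains the Minkowski average of the $p$ segments $[\pi(x_k^-),\pi(x_k^+)]$, which has volume $p^{-p}|\det Z|$. So for every basis $(u_1,\dots,u_p)$, the defect is within a constant factor of $\prod_k\|Zu_k\|/|\det Z|$. Lemma~\ref{lemma_lll} therefore yields the basis $U'$ of item (3) in $O(1+\log\delta(U,K))$ time.

Let $D$ be the set of nonzero vectors $\sum_k\alpha_ku'_k$ with integer coefficients $|\alpha_k|\le p2^p\gamma$. It has constant size and contains $U'$. For any $u=\sum_k\alpha_ku'_k$, Cramer's rule and Hadamard's inequality give
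\[
    |\alpha_k|\le\frac{\|Zu\|\prod_{l\ne k}\|Zu'_l\|}{|\det Z|}\le\gamma\,\frac{\|Zu\|}{\|Zu'_k\|}.
\]
If $u$ is a nonzero integer vector outside $D$, then $|\alpha_k|>p2^p\gamma$ for some $k$, and \eqref{eq_norm} gives
\[
    w_u(K)\ge w_u(W_0)\ge\|Zu\|/p>2^p\|Zu'_k\|\ge w_{u'_k}(K)\ge w(K).
\]
Hence $w(K)$ is attained in $D$. For each $u\in D$, maximize and minimize $u\cdot\pi(x)$ over $K$. This gives item (1). Let $W$ consist of $W_0$ and all these optimal vertices. Then $w_u(W)=w_u(K)$ for $u\in D$, and $w_u(W)>w(K)$ for all other nonzero integer $u$. This gives item (2).

Finally, maximize and minimize over $K$ each of the $d$ linearly independent forms $u'_1\cdot\pi(x),\dots,u'_p\cdot\pi(x),x_{p+1},\dots,x_d$. The union $F$ of the $2d$ certificates satisfies item (4). In total we have solved $O(1)$ linear programs and reduced one basis.
\end{proof}

\subsection{Search}
We now take the setting of Theorem~\ref{thm_search}, and tabulate the powers $2^0,\dots,2^J$ in $O(s)$ time. For a set of groups $I\subset\{1,\dots,m\}$, let $K_j(I)=\bigcap_{i\in I}H_i^j$. Since $b_i,g_i\ge0$, we have
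\begin{equation}\label{eq_nested}
    0\in K_0\subset K_j(I)\subset K_{j+1}(I)\subset2K_j(I).
\end{equation}
In particular, if $K_j(I)$ is bounded for one $j$, then it is a solid polytope for every $j$.

The recursive procedure \textbf{Search} receives a set $I$, indices $\lo<\up$, a basis $U$ and a depth $t$. We call the input \textit{valid} if $K_{\up}(I)$ is bounded and $w(K_{\up}(I))>\omega$. The procedure is to return
\[
    j(I)=\min\{j\mid\lo<j\le\up,\ w(K_j(I))>\omega\}.
\]
Nothing is assumed about $w(K_{\lo}(I))$. The initial call has all $m$ groups, $\lo=0$, $\up=J$, the standard basis, and $t=0$. Set
\[
    B=2d+1\qquad\text{and}\qquad\varepsilon=\frac1{4B(1+B\kappa)}.
\]
A \textit{net} of $I$ is the subset selected by Lemma~\ref{lemma_net} from the inequalities $a_i\cdot x\le b_i+\lambda g_i$, $i\in I$, in the variables $(x,\lambda)$. One inequality stands for a whole group, so the same net serves every index. The procedure is given in Algorithm~\ref{pseudo_search}. All its variables are local to the call.

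\begin{algorithm}[ht]
    \DontPrintSemicolon
    \SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
    \Input{A valid tuple $(I,\lo,\up,U,t)$}
    \Output{The index $j(I)$}
    \For{$2^t$ rounds, stopping early if $\up-\lo=1$}{
        $j\longleftarrow\lfloor(\lo+\up)/2\rfloor$\;
        Compute $w(K_j(I))$ by \textbf{Probe}$(K_j(I),U)$\;
        \leIf{$w(K_j(I))>\omega$}{$\up\longleftarrow j$}{$\lo\longleftarrow j$}
    }
    \lIf{$\up-\lo=1$}{\Return $\up$}
    Obtain $U'$ and $F\subset I$ from \textbf{Probe}$(K_{\up}(I),U)$\;
    $R\longleftarrow F\cup(\text{a net of }I)$\;
    \For{$B$ rounds}{
        $j\longleftarrow\textbf{Search}(R,\lo,\up,U',t+1)$\;
        Obtain $W$ from \textbf{Probe}$(K_j(R),U')$\;
        $R\longleftarrow R\cup\{i\in I\mid W\not\subset H_i^j\}$\;
    }
    \Return $j$\;
    \caption{Pseudocode for \textbf{Search}}\label{pseudo_search}
\end{algorithm}

\begin{lemma}\label{lemma_correct}
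On a valid input, \textbf{Search} returns $j(I)$, and all its recursive calls have valid inputs.
\end{lemma}
\begin{proof}
We use induction on $\up-\lo$. Let $j^*=j(I)$. By \eqref{eq_nested}, the width of $K_j(I)$ is nondecreasing in $j$, so the first loop preserves validity and does not change $j^*$. If it ends with $\up-\lo=1$, the answer is correct. Otherwise it has shortened the range. Throughout the second loop we have $F\subset R\subset I$. Thus $K_{\up}(R)$ is bounded and contains $K_{\up}(I)$, and the recursive calls are valid. By induction they return $j(R)$, taken with respect to the shortened range.

Adding groups can only decrease widths. So the values $j(R)$ are nondecreasing from round to round, and they never exceed $j^*$. It suffices to show that at most $2d=B-1$ rounds have $j(R)<j^*$.

Suppose there is such a round. Then $j^*-1>\lo$, so $w_u(K_{j^*-1}(I))\le\omega$ for some nonzero $u\in\Z^p$. Let $G\subset I$ be the union of the certificates for the maximum and the minimum of $u\cdot\pi(x)$ over $K_{j^*-1}(I)$. Then
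\[
    |G|\le2d\qquad\text{and}\qquad w_u(K_{j^*-1}(G))\le\omega.
\]
Consider any round with $j=j(R)<j^*$. Its set $W$ satisfies
\[
    w_u(W)\ge w(W)=w(K_j(R))>\omega.
\]
Since $K_j(G)\subset K_{j^*-1}(G)$, the set $W$ does not lie in $K_j(G)$. So $W\not\subset H_i^j$ for some $i\in G$. This $i$ is not yet in $R$, because $W\subset K_j(R)$, and the round adds it to $R$. This can happen at most $|G|\le2d$ times.
\end{proof}

The next lemma shows that the number of groups and the cost of lattice reduction both fall with the depth. Put $s_t=s/2^{2^t}$.

\begin{lemma}\label{lemma_shrink}
Every call at depth $t$ satisfies the following, with constants independent of $t$.
\begin{enumerate}
    \item $|I|\le m/(4B)^t+O(1)$.
    \item $s_t=\Omega(1)$.
    \item Every probe made by the call itself has defect $2^{O(s_t)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) In the second loop, for every $x\in W$, the point $(x,2^j)$ satisfies the inequalities of the net. So $x$ lies outside $H_i^j$ for at most $\varepsilon|I|$ groups $i\in I$, and a round adds at most $\kappa\varepsilon|I|$ groups. Hence
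\[
    |R|\le(1+B\kappa)\varepsilon|I|+O(1)=|I|/(4B)+O(1)
\]
at all times. Summing a geometric series gives (1).

(2) This is clear for $t=0$. Suppose a call at depth $t$ reaches its second loop, and let $\ell=\up-\lo\ge2$ at that time. The range has been bisected $1+2+\dots+2^t=2^{t+1}-1$ times on the path from the initial call. Thus $\ell\le\lceil2J/2^{2^{t+1}}\rceil$. Since $\ell\ge2$, this implies
\begin{equation}\label{eq_range}
    2\le\ell\le4J/2^{2^{t+1}}=O(s_{t+1}),
\end{equation}
which proves (2) at depth $t+1$.

(3) We claim that on entry to a call at depth $t$,
\begin{equation}\label{eq_invariant}
    w_U(K_{\up}(I))\le2^{O(s_t)}\vol(K_{\lo}(I)).
\end{equation}
For the initial call, the vertices of $K_J$ are short, so the left side is $2^{O(s)}$. Also $\pi(K_0)$ contains a $p$-simplex with short vertices, so $\vol(K_0)\ge2^{-O(s)}$.

For a recursive call made from depth $t$, we have
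\begin{align*}
    w_{U'}(K_{\up}(R))&=w_{U'}(K_{\up}(I))&&\text{since }F\subset R\subset I,\\
    &\le\kappa\vol(K_{\up}(I))&&\text{by Proposition~\ref{prop_probe}(3)},\\
    &\le\kappa\,2^{p\ell}\vol(K_{\lo}(I))&&\text{by \eqref{eq_nested}},\\
    &\le\kappa\,2^{p\ell}\vol(K_{\lo}(R))&&\text{since }R\subset I.
\end{align*}
By \eqref{eq_range}, this is \eqref{eq_invariant} at depth $t+1$. The argument does not use \eqref{eq_invariant} at depth $t$, so the constants do not accumulate.

By \eqref{eq_nested}, inequality \eqref{eq_invariant} bounds $\delta(U,K_j(I))$ for every $j$ from $\lo$ to $\up$. This covers the probes that use $U$. In the same way, the displayed chain covers the probes that use $U'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_search}]
The initial call is valid, and it returns the required index by Lemma~\ref{lemma_correct}. Every probed polytope is an intersection of some of the original halfspaces $H_i^j$. So by Proposition~\ref{prop_probe}, a single $O(s)$ bound holds for the lengths of the numbers at all depths.

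There are at most $B^t$ calls at depth $t$. Each makes at most $2^t+B+1$ probes and spends $O(|I|)$ further time. By Lemma~\ref{lemma_shrink}, a probe costs $O(m/(4B)^t+s_t)$. The total time is therefore
\[
    \sum_{t\ge0}(2B)^t\cdot O\!\left(\frac m{(4B)^t}+\frac s{2^{2^t}}\right)
    =O\!\left(m\sum_{t\ge0}2^{-t}+s\sum_{t\ge0}\frac{(2B)^t}{2^{2^t}}\right)=O(m+s).\qedhere
\]
\end{proof}

\section{Integer programming in fixed dimension}\label{sec_main}

We prove Theorem~\ref{thm_main} by induction on $p$. A point is \textit{feasible} if it satisfies the constraints and lies in $\Z^p\times\R^{d-p}$. The \textit{relaxation} is the program without the integrality condition. Following \cite{eisenbrand2001a,eisenbrand2003}, we cut off a cap of the relaxation that is wide enough to contain a feasible point, yet narrow enough to meet only $O(1)$ parallel lattice hyperplanes. Algorithm~\ref{pseudo_main} lists the three stages.

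\begin{algorithm}[ht]
    \DontPrintSemicolon
    \SetKwInOut{Input}{input}\SetKwInOut{Output}{output}
    \Input{A program of the form \eqref{eq_ip}}
    \Output{An optimal solution, or a report of infeasibility or unboundedness}
    Pass to a polytope $P$ and an objective with a unique minimum on $P$\;
    Find a polytope $K\subset P$ of lattice width at most $2\omega_p$ that contains all optimal solutions\;
    Recurse on the $O(1)$ lattice hyperplanes that meet $K$ in a thinnest direction\;
    \caption{Pseudocode for Theorem~\ref{thm_main}}\label{pseudo_main}
\end{algorithm}

\subsection{Stage 1}
This stage consists of standard normalizations and takes $O(m)$ time. If the relaxation is infeasible, we stop. If it is unbounded, then it has an integer recession direction along which the objective decreases, so \eqref{eq_ip} is either infeasible or unbounded. We decide which by replacing $c$ with $0$. We may thus assume that the relaxation has a finite optimum.

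Let $H\ge1$ be the largest absolute value among $1$ and the entries of $A$ and $b$. Put
\[
    \Gamma=(d+1)!\,H^d\qquad\text{and}\qquad P=\{x\in[-\Gamma,\Gamma]^d\mid Ax\le b\}.
\]

\begin{lemma}\label{lemma_cube}
For every $x$ with $Ax\le b$, there is $x'\in P$ with $x-x'\in\Z^d$ and $c\cdot x'\le c\cdot x$.
\end{lemma}
\begin{proof}
The polyhedron $Ax\le b$ is the sum of a polytope and a cone generated by integer vectors, where all vertices and generators have entries of absolute value at most $d!H^d$ \cite[proof of Theorem 17.1]{schrijver1986}. By Carath\'eodory's theorem, $x=y+\sum_k\mu_kr_k$, with $y$ in the polytope, $\mu_k\ge0$, and at most $d$ generators $r_k$. The relaxation is bounded, so $c\cdot r_k\ge0$. Take $x'=x-\sum_k\lfloor\mu_k\rfloor r_k$.
\end{proof}

So it suffices to optimize over $P$. If $p=0$, Lemma~\ref{lemma_lp} finishes the task. Assume from now on that $p\ge1$.

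A \textit{fiber} is a set $P\cap\pi^{-1}(z)$ with $z\in\Z^p$. We call a point \textit{basic} if it is a vertex of $P$ or of a fiber. Let $\Delta=d!\,H_A^d$, where $H_A$ is the largest absolute value among $1$ and the entries of $A$. By Cramer's rule, the coordinates of a basic point have a common denominator at most $\Delta$. Hence the values of an integer linear form at two basic points are either equal or at least $\Delta^{-2}$ apart. Put
\[
    N=4\Gamma\Delta^2\qquad\text{and}\qquad c'=N^dc+(N^{d-1},\dots,N,1).
\]

\begin{lemma}\label{lemma_perturb}
The objective $c'$ takes distinct values at distinct basic points. Every feasible point of $P$ that is optimal for $c'$ is also optimal for $c$.
\end{lemma}
\begin{proof}
Let $x\ne y$ be basic. Then $c'\cdot(x-y)$ is the sum of $c\cdot(x-y),x_1-y_1,\dots,x_d-y_d$ with weights $N^d,N^{d-1},\dots,1$. Suppose the first nonzero term has weight $N^r$. In absolute value it contributes at least $N^r\Delta^{-2}$, and the later terms together contribute less than $4\Gamma N^{r-1}=N^r\Delta^{-2}$. So $c'$ orders the basic points lexicographically by $(c\cdot x,x_1,\dots,x_d)$.

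A feasible point that is optimal for $c'$ minimizes $c'$ on its fiber, so it is basic. Some basic feasible point is optimal for $c$, and comparing the two proves the second claim.
\end{proof}

In the remaining stages, optimality refers to $c'$. The numbers $\Gamma$ and $N$ and the entries of $c'$ all have $O(s)$ bits.

\subsection{Stage 2}
Here we apply the search of Section~\ref{sec_search}.

\begin{lemma}\label{lemma_cap}
In $O(m+s)$ time, we can find a polytope $K\subset P$ that contains all optimal solutions in $P$, together with a short vector $u\in\Z^p\setminus\{0\}$ such that $w_u(K)\le2\omega_p$.
\end{lemma}
\begin{proof}
Probe $P$ with the standard basis. A solid polytope with short vertices has defect $2^{O(s)}$ in this basis, so this takes $O(m+s)$ time. If $P$ is not solid, or if $w(P)\le\omega_p$, we take $K=P$.

Otherwise, compute the vertex $v$ of $P$ that minimizes $c'$, and consider the caps
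\[
    C_j=\{x\in P\mid c'\cdot(x-v)\le2^j/N\}.
\]
Choose $J=O(s)$ with $2^J\ge2\Gamma N\|c'\|_1$. Then $C_J=P$, so $w(C_J)>\omega_p$.

By Lemma~\ref{lemma_perturb}, every vertex $y\ne v$ of $P$ has $c'\cdot(y-v)\ge\Delta^{-2}$. If a point $x\in C_0$ is written as a convex combination of vertices, then the vertices other than $v$ have total weight at most $\Delta^2/N=1/(4\Gamma)$. Thus $\|x-v\|_\infty\le1/2$, and $w(C_0)\le1\le\omega_p$.

Let $a_i\cdot x\le b_i$ be the $m+2d$ inequalities of $P$. The translate $K_j=C_j-v$ is defined by
\[
    a_i\cdot x\le b_i-a_i\cdot v\quad\text{for all }i,\qquad\text{and}\qquad Nc'\cdot x\le2^j.
\]
After clearing denominators, this has the form required by Theorem~\ref{thm_search}. The objective gives a group of $J+1$ distinct halfspaces. Each inequality of $P$ gives a group with $g_i=0$, whose right-hand side is nonnegative because $v\in P$. The polytope $K_0$ is solid because $P-v=K_J\subset2^JK_0$.

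Theorem~\ref{thm_search} finds the least $j$ with $w(C_j)>\omega_p$ in $O(m+s)$ time. Put $K=C_j$. By Lemma~\ref{lemma_flat}, $K$ contains a feasible point. It is a sublevel set of the objective in $P$, so it contains all optimal solutions. Finally, $j\ge1$, and \eqref{eq_nested} gives $w(K)\le2w(C_{j-1})\le2\omega_p$. One more probe finds $u$.
\end{proof}

\subsection{Stage 3}
It remains to branch as in Lenstra's algorithm.

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Take $K$ and $u$ from Lemma~\ref{lemma_cap}, and divide $u$ by the greatest common divisor of its entries. This does not increase $w_u(K)$. With $p-1$ runs of the extended Euclidean algorithm, we find a unimodular matrix $V$ with $O(s)$-bit entries and $u^{\mathsf T}V=(1,0,\dots,0)$. All this takes $O(s)$ time.

Two linear programs give the range of $u\cdot\pi(x)$ on $K$, which contains at most $2\omega_p+1$ integers. For each such integer $z$, substitute
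\[
    \pi(x)=V(z,y_2,\dots,y_p)^{\mathsf T}
\]
into the inequalities of $P$ and into the objective $c'$. The result is a program with $p-1$ integer variables, $m+2d$ constraints and $O(s)$-bit coefficients. Its feasible points correspond exactly to the feasible points of $P$ with $u\cdot\pi(x)=z$.

By induction, each of these programs is solved in $O(m+s)$ time. If $P$ has a feasible point, then it has an optimal one, which lies in $K$ and so belongs to one of the programs. We return the best solution found, or report infeasibility if there is none. The recursion has constant depth and constant branching. So the total time is $O(m+s)$, and all numbers have $O(s)$ bits.
\end{proof}

\section{Large right-hand sides and objectives}\label{sec_matrix}

To prove Theorem~\ref{thm_matrix}, we replace $b$ and $c$ by vectors with $O(\sigma)$-bit entries. Both replacements are known, and we only need to check their cost. The number $\Delta=2^{O(\sigma)}$ from Stage 1 bounds all subdeterminants of $A$. For $b$ we use the proximity theorem of Cook, Gerards, Schrijver and Tardos.

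\begin{lemma}[{\cite[Theorem 1 and Remark 1]{cook1986}}]\label{lemma_proximity}
Suppose that \eqref{eq_ip} has an optimal solution and that $v$ is an optimal solution of its relaxation. Then \eqref{eq_ip} has an optimal solution $x$ with $\|x-v\|_\infty\le d\Delta$.
\end{lemma}

For $c$ we use the construction of Frank and Tardos, which we repeat in order to count its operations.

\begin{lemma}[\cite{frank1987}]\label{lemma_ft}
Given $c\in\Z^d$ and an integer $Q\ge2$, both short, we can find in $O(\log Q)$ time a vector $\bar c\in\Z^d$ with $O(\log Q)$-bit entries such that $\sgn(\bar c\cdot z)=\sgn(c\cdot z)$ for all $z\in\Z^d$ with $\|z\|_1\le Q$.
\end{lemma}
\begin{proof}
We use induction on the number of nonzero entries of $c$. If $c=0$, take $\bar c=0$. Otherwise let $\alpha=c/\|c\|_\infty$ and $q_0=2^{d(d+1)}(4Q)^d$. Round the entries of $\alpha$ to multiples of $1/(4Qq_0)$, and apply the simultaneous approximation algorithm of \cite[Proposition 1.39]{lll1982} with accuracy $1/(4Q)$. This gives an integer $1\le q\le q_0$ and a vector $y\in\Z^d$ with
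\[
    \|q\alpha-y\|_\infty\le1/(2Q).
\]
That algorithm reduces one basis of dimension $d+1$ with $O(\log Q)$-bit entries, so it takes $O(\log Q)$ time by Lemma~\ref{lemma_lll}.

The integer vector $r=\|c\|_\infty(q\alpha-y)$ has $\|r\|_\infty\le\|c\|_\infty$. It vanishes wherever $\alpha$ has an entry in $\{0,\pm1\}$, so it has fewer nonzero entries than $c$. Compute $\bar r$ recursively and put $\bar c=(Q\|\bar r\|_\infty+1)y+\bar r$. Let $z\in\Z^d$ with $\|z\|_1\le Q$. If $y\cdot z\ne0$, then $c\cdot z$ and $\bar c\cdot z$ both have the sign of $y\cdot z$. If $y\cdot z=0$, both have the sign of $r\cdot z$. The recursion has depth at most $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_matrix}]
As in Stage 1, we may assume that the relaxation has an optimal solution $v$, and we find one in $O(m)$ time. Translate the program so that the integer point $\lfloor v\rfloor$ becomes the origin. By Lemma~\ref{lemma_proximity}, adding the constraints $\|x\|_\infty\le\rho$ with $\rho=d\Delta+1$ changes neither feasibility nor the optimal value.

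On this cube, $|a_i\cdot x|\le\tau$ for every row $a_i$ of $A$, where $\tau=d\rho H_A$. So we may replace each right-hand side by the nearest integer in $[-\tau-1,\tau]$ without changing the polytope. The constraints now have $O(\sigma)$-bit coefficients.

The difference of two basic points of this polytope is a positive multiple of an integer vector $z$ with $\|z\|_1\le Q$, where $Q=2d\rho\Delta^2$. Lemma~\ref{lemma_ft} gives, in $O(\sigma)$ time, an objective $\bar c$ that compares basic points exactly as $c$ does. For either objective, the optimal solutions are the convex combinations of optimal vertices of a common fiber. Hence $c$ and $\bar c$ have the same optimal solutions. Theorem~\ref{thm_main} solves the new program in $O(m+\sigma)$ time.
\end{proof}

\section{Bit complexity}\label{sec_bit}

We now charge each operation of the random access machine by its bit cost. The term $s$ in Theorem~\ref{thm_main} comes from a small number of lattice reductions and greatest common divisors, and faster algorithms are available for both.

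\begin{lemma}[\cite{schonhage1971,eisenbrand2001b}]\label{lemma_fast}
The greatest common divisor of two $O(s)$-bit integers, with its B\'ezout coefficients, can be computed with $O(\mathsf M(s)\log s)$ bit operations. A shortest nonzero vector of a lattice of fixed dimension $p$, given by a basis with $O(s)$-bit entries, can be computed with $O(\mathsf M(s)\log^{p-1}s)$ bit operations.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm_bit}]
The constraints are distinct, so $\log m=O(s)$ and all indices have $O(s)$ bits. We run the algorithm of Theorem~\ref{thm_main} with three changes.

First, we write down each power $2^j$ when it is needed and do not tabulate the powers. Second, Stage 3 uses Lemma~\ref{lemma_fast} in place of Euclid's algorithm. Third, \textbf{Probe} computes a Korkine--Zolotarev basis in place of calling Lemma~\ref{lemma_lll}. To do so, it finds a shortest vector, extends it to a basis, recurses on the projection orthogonal to that vector, and lifts and size-reduces the result. This takes $O(1)$ applications of Lemma~\ref{lemma_fast} and $O(1)$ other operations on short numbers, so it costs $s\log^{O(1)}s$ bit operations. Such a basis is LLL-reduced, and so it meets the output guarantee of Lemma~\ref{lemma_lll}.

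By Lemma~\ref{lemma_shrink}(2), the depth of \textbf{Search} is $O(\log\log s)$. There are $O((2B)^t)$ probes at depth $t$, and hence $\log^{O(1)}s$ probes in all. By Lemma~\ref{lemma_shrink}(1), the work outside lattice reduction amounts to
\[
    \sum_{t=0}^{O(\log\log s)}(2B)^t\cdot O\!\left(\frac m{(4B)^t}+1\right)=O(m+\log^{O(1)}s)
\]
operations on short numbers. The whole algorithm starts \textbf{Search} $O(1)$ times. Outside these searches it uses $O(1)$ probes, $O(1)$ greatest common divisors and $O(m)$ other operations. The total is $O(m\,\mathsf M(s)+s\log^{O(1)}s)$ bit operations.
\end{proof}

\begin{thebibliography}{99}

\bibitem{betke1993}
U.~Betke and M.~Henk, \emph{Approximating the volume of convex bodies}, Discrete Comput. Geom. \textbf{10} (1993), 15--21.

\bibitem{chan2018}
T.~M. Chan, \emph{Improved deterministic algorithms for linear programming in low dimensions}, ACM Trans. Algorithms \textbf{14} (2018), no.~3, article 30.

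\bibitem{chan2025}
T.~M. Chan and I.~M. Hair, \emph{A linear time algorithm for the maximum overlap of two convex polygons under translation}, Proc. SoCG 2025, LIPIcs 332, article 31. arXiv:2504.18352.

\bibitem{chazelle1996}
B.~Chazelle and J.~Matou\v{s}ek, \emph{On linear-time deterministic algorithms for optimization problems in fixed dimension}, J. Algorithms \textbf{21} (1996), 579--597.

\bibitem{clarkson1995}
K.~L. Clarkson, \emph{Las Vegas algorithms for linear and integer programming when the dimension is small}, J. ACM \textbf{42} (1995), 488--499.

\bibitem{cook1986}
W.~Cook, A.~M.~H. Gerards, A.~Schrijver, and \'E.~Tardos, \emph{Sensitivity theorems in integer linear programming}, Math. Programming \textbf{34} (1986), 251--264.

\bibitem{eisenbrand2003}
F.~Eisenbrand, \emph{Fast integer programming in fixed dimension}, Proc. ESA 2003, LNCS 2832, 196--207.

\bibitem{eisenbrand2005}
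F.~Eisenbrand and S.~Laue, \emph{A linear algorithm for integer programming in the plane}, Math. Programming \textbf{102} (2005), 249--259.

\bibitem{eisenbrand2001a}
F.~Eisenbrand and G.~Rote, \emph{Fast 2-variable integer programming}, Proc. IPCO 2001, LNCS 2081, 78--89.

\bibitem{eisenbrand2001b}
F.~Eisenbrand and G.~Rote, \emph{Fast reduction of ternary quadratic forms}, Proc. CaLC 2001, LNCS 2146, 32--44.

\bibitem{frank1987}
A.~Frank and \'E.~Tardos, \emph{An application of simultaneous Diophantine approximation in combinatorial optimization}, Combinatorica \textbf{7} (1987), 49--65.

\bibitem{kannan1987}
R.~Kannan, \emph{Minkowski's convex body theorem and integer programming}, Math. Oper. Res. \textbf{12} (1987), 415--440.

\bibitem{kannan1988}
R.~Kannan and L.~Lov\'asz, \emph{Covering minima and lattice-point-free convex bodies}, Ann. of Math. \textbf{128} (1988), 577--602.

\bibitem{kweon2023}
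H.~J. Kweon and H.~Zhu, \emph{Maximum overlap area of a convex polyhedron and a convex polygon under translation}, Proc. SoCG 2023, LIPIcs 258, article 61. arXiv:2301.02949.

\bibitem{lll1982}
A.~K. Lenstra, H.~W. Lenstra, Jr., and L.~Lov\'asz, \emph{Factoring polynomials with rational coefficients}, Math. Ann. \textbf{261} (1982), 515--534.

\bibitem{lenstra1983}
H.~W. Lenstra, Jr., \emph{Integer programming with a fixed number of variables}, Math. Oper. Res. \textbf{8} (1983), 538--548.

\bibitem{megiddo1984}
N.~Megiddo, \emph{Linear programming in linear time when the dimension is fixed}, J. ACM \textbf{31} (1984), 114--127.

\bibitem{reis2023}
V.~Reis and T.~Rothvoss, \emph{The subspace flatness conjecture and faster integer programming}, Proc. FOCS 2023, 974--988.

\bibitem{schonhage1971}
A.~Sch\"onhage, \emph{Schnelle Berechnung von Kettenbruchentwicklungen}, Acta Inform. \textbf{1} (1971), 139--144.

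\bibitem{schrijver1986}
A.~Schrijver, \emph{Theory of Linear and Integer Programming}, Wiley, 1986.

\end{thebibliography}
\end{document}
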